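\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[boxed]{algorithm2e}

\title{Greedy Covers for Nonnegative Moment Systems\\ and Agnostic Learning of Sums of ReLUs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\iprod}[1]{\langle #1 \rangle}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\tp}[1]{^{\otimes #1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\begin{document}
\maketitle

\begin{abstract}
We give an efficient algorithm for extrapolating the moments of an unknown nonnegative measure on the sphere. From an arbitrary estimate of one even moment tensor, it builds a subspace of polynomial dimension that approximately contains a higher moment tensor. The squared error at most doubles, up to an arbitrarily small additive term. Nothing is assumed about the number or the positions of the atoms.

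We use this to learn positive combinations of bias-free ReLUs in the agnostic model, with Gaussian inputs in $d$ dimensions. Our algorithm has squared loss $(1+\gamma)\opt+\eps$ and runs in time $(d/\eps)^{O(\gamma^{-2/3})}$, where $\opt$ is the best loss of a positive network of \emph{any} width. Such an approximation scheme was known for a single ReLU, while the recent polynomial time algorithms for $k$ ReLUs have a cost that grows with $k$.

The exponent $\gamma^{-2/3}$ is optimal for correlational statistical query algorithms. Our hypothesis is a polynomial, and we prove that returning a positive network is NP-hard, even if a factor $k^{0.99}$ may be lost against the best network of width $k$.
\end{abstract}

\section{Introduction}\label{sec:intro}
The \emph{method of moments} studies a hidden collection of unit vectors $v_1,\dots,v_k\in\rr^d$ and weights $w_1,\dots,w_k$ through the tensors
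\begin{equation}\label{eq:moments}
M_n=\sum_i w_i\,v_i\tp{n}.
\end{equation}
For each $n$, this is a linear system in the weights, with one column for every point of the sphere.

There are two obstacles to using it. Decomposing a tensor is NP-hard in general~\cite{HL}, and for large $n$ we cannot even store the $d^n$ entries of $M_n$. Liu and Li~\cite{LL} and Diakonikolas and Kane~\cite{DK24} overcome the second obstacle for nonnegative weights. They use lower moments to find a small subspace that contains the next moment, and estimate the next moment only inside that subspace. Their analysis needs the lower moments to an accuracy that is inverse polynomial in $k$. This is available when the errors come from sampling. It is not available when the model is only approximately correct, or when $k$ is unbounded.

We show that nonnegativity by itself allows such a step, however large the error and however many atoms there are.

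\begin{theorem}\label{thm:extend-informal}(Informal)
Suppose the weights are nonnegative and sum to at most one. Given any succinctly described tensor $X$ of order $2t$, and $2t\le n\le O(t)$, we can efficiently compute a subspace $Z$ of dimension $\mathrm{poly}(d,n,\norm{X},1/\delta)$ such that
$\dist(M_n,Z)^2\le 2\norm{X-M_{2t}}^2+\delta$.
\end{theorem}

Two features matter here. The factor $2$ does not depend on $k$, $d$ or $n$. Also, the dimension of $Z$ does not depend on the length of the description of $X$, so the theorem can be iterated without the subspaces growing from round to round.

Our method resembles the work of Bhaskara, Suresh and Zadimoghaddam~\cite{BSZ} on nonnegative linear systems. Their idea is that nonnegativity can replace every conditioning assumption. After normalization, the unknown solution is a probability distribution on the columns. One then covers the right hand side greedily, as in set cover, and analyzes the result by averaging over the unknown solution, which is never identified. Our argument for the system~\eqref{eq:moments} has a similar shape, with two differences. Our potential is a sum of squares where theirs is exponential, and our greedy step adds a direction that need not be a column. Section~\ref{sec:lower} shows that the second difference is necessary for our application.

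The nested subspaces that store our covers come from~\cite{LL,DK24}. As linear algebra, the greedy step is the tensor train truncation of Oseledets~\cite{Ose}. That such truncations preserve correlations with low-rank tensors is the basis of the agnostic learner for matrix product states of Bakshi et al.~\cite{BBK}. The main new ingredient is a way to lengthen a cover by \emph{restarting} it, which loses only a constant factor on symmetric tensors.

\subsubsection*{Learning sums of ReLUs}
Let $\sigma(s)=\max(s,0)$. A \emph{positive network} of width $k$ is a function
\[ F(x)=\sum_{i=1}^k w_i\,\sigma(\iprod{v_i,x}),\qquad w_i\ge0,\quad \norm{v_i}=1. \]
The learner receives examples $(x,y)$ with $x\sim N(0,I_d)$, and wants a function $\hat f$ with small loss $\E(\hat f(x)-y)^2$.

Most work on this problem assumes that $\E[y\mid x]$ is exactly such a network. Diakonikolas, Kane, Kontonis and Zarifis~\cite{DKKZ} gave an algorithm with running time $\mathrm{poly}(d/\eps)+(k/\eps)^{O(k^2)}$. They also showed that with signed weights, correlational statistical query (CSQ) algorithms have complexity $d^{\Omega(k)}$. Diakonikolas and Kane obtained the running times $\mathrm{poly}(d)(k/\eps)^{O(\log^2k)}$~\cite{DK20} and $\mathrm{poly}(d,k)2^{\mathrm{poly}(1/\eps)}$~\cite{DK24}. Very recently, Diakonikolas, Diakonikolas, Wang and Zarifis~\cite{DDWZ} and Zheng~\cite{Zheng} reached $\mathrm{poly}(d,k,1/\eps)$, which answered a question highlighted in~\cite{CKM}. Zheng also treats arbitrary labels, and for them returns a positive network of width $O(k\log(2/\eps))$.

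\paragraph{The agnostic setting.}
We allow arbitrary labels, and we compete with the infimum $\opt$ of the loss over positive networks of \emph{all} widths. This is the nonnegative, Gaussian case of the convex neural networks of Bach~\cite{Bach}, who left the existence of efficient algorithms for those models open.

Polynomial regression achieves $\opt+\eps$ in time $d^{O(\eps^{-2/3})}$, and an exponent growing with $1/\eps$ is needed in the statistical query model already for one ReLU~\cite{DKPZ}. The natural goal is therefore a multiplicative approximation. For a single ReLU, Diakonikolas, Goel, Karmalkar, Klivans and Soltanolkotabi~\cite{DGKKS} gave a constant factor algorithm and an approximation scheme. To our knowledge, it was open whether any constant factor can be achieved in polynomial time when the width grows. We obtain an approximation scheme in which the width plays no role.

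\begin{theorem}\label{thm:learn-informal}(Informal)
Suppose $x\sim N(0,I_d)$ and $\E y^4\le1$. For every $\gamma\in(0,1]$, there is an algorithm with time and sample complexity $(d/\eps)^{O(\gamma^{-2/3})}$ that, with high probability, returns a hypothesis of loss at most $(1+\gamma)\opt+\eps$.
\end{theorem}

The formal version is Theorem~\ref{thm:learn}. It also shows that if $\E[y\mid x]$ is a positive network, then it can be learned in time $\mathrm{poly}(d,1/\eps)$, even when its width is exponential. This does not follow by subsampling the network and calling a $\mathrm{poly}(d,k,1/\eps)$ algorithm. Keeping $k$ neurons introduces a squared error of order $1/k$, which such an algorithm need not tolerate.

\paragraph{Can the guarantee be improved?}
Our hypothesis is a succinctly represented polynomial, so the learner is improper. We prove that unless $\mathrm{NP}=\mathrm{RP}$, a polynomial time learner that returns a positive network, of any width, must lose a factor nearly linear in $k$ against networks of width $k$. Thus no method that returns nonnegative weights on a list of directions can give a constant factor. We also note that the exponent $\gamma^{-2/3}$ is optimal among CSQ algorithms, even for one ReLU. Both statements are in Section~\ref{sec:lower}. We do not address biases or non-Gaussian inputs, and we have not optimized the constant in the exponent.

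\subsection{Basic notation}
Tensors carry the Euclidean norm, and functions on $\rr^d$ carry the norm of $L^2(N(0,I_d))$. We write $\cH_n$ for the symmetric tensors in $(\rr^d)\tp n$, and $\Sym$ for the projection onto $\cH_n$. All projections are orthogonal. For a tensor $X\in\rr^{d_1}\otimes\dots\otimes\rr^{d_\ell}$, the \emph{flattening} $X_{(j)}$ is the matrix whose rows are indexed by the first $j$ factors and whose columns are indexed by the others.

We say that $X$ is given as a \emph{train of rank $R$} if we are given matrices $G_j(i)$, with at most $R$ rows and columns, such that $X(i_1,\dots,i_\ell)=G_1(i_1)\cdots G_\ell(i_\ell)$. Ranks add under sums, and do not grow when a linear map is applied to one factor. Two trains can be contracted along their first $j$ factors in polynomial time, by summing over $i_1,\dots,i_j$ in this order. In particular we can compute inner products.

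The running times of our algorithms count operations on real numbers. We treat diagonalizing an explicit symmetric matrix as a polynomial time operation.

\section{Approximate covers of moments}\label{sec:cover}
\subsection{Outline}
We work with subspaces that can be described one tensor factor at a time.

\begin{defn}
A \emph{chain} of length $t$ is a sequence of subspaces $W_0=\rr$ and $W_j\subseteq W_{j-1}\otimes\rr^{d_j}$, for $1\le j\le t$. Its \emph{size} is $\max_j\dim W_j$. It is stored by writing an orthonormal basis of each $W_j$ in terms of the basis of $W_{j-1}$ and the standard basis of $\rr^{d_j}$.
\end{defn}

Unless stated otherwise, $d_j=d$. An element of $W_t$ is a train whose rank is at most the size of the chain. Let $E_j$ be the orthogonal complement of $W_j$ in $W_{j-1}\otimes\rr^{d_j}$. We write $P_j$ and $D_j$ for the projections onto $W_j$ and $E_j$, and put $Q_j=I-P_j$. On a longer tensor these operators act on the first $j$ factors. With this convention,
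\begin{equation}\label{eq:nested}
Q_j=D_1+\dots+D_j,\qquad 0=Q_0\preceq Q_1\preceq\dots\preceq Q_t .
\end{equation}

One can think of a chain as reading the factors of a tensor from left to right, where $D_j$ is the event that it fails at factor $j$. We first find, greedily, a small chain that seldom fails on $M_{2t}$. To read $n$ factors, we restart this chain whenever it finishes or fails, and give up only after several failures. For a symmetric tensor, no attempt is more likely to fail than the first one, so giving up is unlikely. Nonnegativity lets us transfer the bound on failures from $M_{2t}$ to $M_n$. The result is as follows.

\begin{theorem}\label{thm:extend}
Let $t,n,L$ be positive integers with $2t\le n\le Lt$, let $\delta\in(0,1)$, and let $X\in(\rr^d)\tp{2t}$ be given as a train. The procedure \textsf{extend} returns a chain $Z$ of length $n$ and size $\big(dn(1+\norm X)/\delta\big)^{O(L)}$, in time polynomial in this bound and in the rank of $X$. For every finite family of unit vectors $v_i$ and weights $w_i\ge0$ with $\sum_iw_i\le1$, the tensors~\eqref{eq:moments} satisfy
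\[ \dist(M_n,Z_n)^2\le2\norm{X-M_{2t}}^2+\delta. \]
\end{theorem}

\subsubsection*{Restarting a chain}
Fix a chain $W$ of length $t$. There are three kinds of \emph{pieces}:
\begin{itemize}
\item the \emph{failed} piece $E_j$, of length $j$, for $1\le j\le t$;
\item the \emph{full} piece $W_t$, of length $t$;
\item the \emph{open} piece $W_j$, of length $j$, for $0\le j<t$.
\end{itemize}
Failed and full pieces are called \emph{closed}. A \emph{parsing} of length $n$ is a sequence of zero or more closed pieces followed by one open piece, with lengths summing to $n$. Its \emph{space} is the tensor product of its pieces. For $s\ge1$, let $W^{[s]}_n$ be the sum of the spaces of the parsings of length $n$ that have fewer than $s$ failed pieces.

\begin{lemma}\label{lem:parse}
The spaces of the parsings of length $n$ form an orthogonal decomposition of $(\rr^d)\tp n$. If $W$ has size $m$, then $W^{[s]}_0,\dots,W^{[s]}_n$ is a chain of size at most $(3tmd)^{n/t+s}$, computable in time polynomial in this bound.
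\end{lemma}
\begin{proof}
Take a parsing of length $n$ with open piece $W_j$. Since $W_j\otimes\rr^d=W_{j+1}\oplus E_{j+1}$, its space tensored with $\rr^d$ is the orthogonal sum of the spaces of two parsings of length $n+1$. (When the new last piece is closed, we append the empty open piece $W_0$.) Every parsing of length $n+1$ arises in this way exactly once. This gives the decomposition by induction. The number of failed pieces never decreases in this step, so $W^{[s]}_{n+1}\subseteq W^{[s]}_n\otimes\rr^d$. The same step expresses the new basis in terms of the old one.

A parsing with fewer than $s$ failed pieces has at most $r=\lfloor n/t\rfloor+s-1$ closed pieces. The dimensions of all the closed pieces sum to at most $tmd+m$, and those of the open pieces to at most $tm$. Hence $\dim W^{[s]}_n\le(1+tmd+m)^r\,tm\le(3tmd)^{r+1}$.
\end{proof}

\subsection{Algorithm}
The procedure \textsf{cover} accepts a train $X\in\rr^{d_1}\otimes\dots\otimes\rr^{d_\ell}$ with $\ell>t$. We allow factors of different dimensions because we use it again in Section~\ref{sec:relu}.

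\begin{algorithm}[!h]
~~procedure \textsf{cover}($X,t,\tau$)\\
\Begin{
\nl Set $W_0=\rr$.

\For{$j=1,\dots,t$}{
\nl Set $W_j=\{0\}$.

\nl While some unit vector $u\in W_{j-1}\otimes\rr^{d_j}$ orthogonal to $W_j$ has $\norm{u^{\top}X_{(j)}}>\tau$, add $u$ to the basis of $W_j$.
}
\nl Output $W$.
}
\BlankLine
~~procedure \textsf{extend}($X,t,n,L,\delta$)\\
\Begin{
\nl Let $W=\textsf{cover}(X,t,\delta/(4t))$.

\nl Let $V$ be the chain $W^{[2]}_0,\dots,W^{[2]}_t$.

\nl Output the chain $Z$ given by $V^{[L]}_0,\dots,V^{[L]}_n$.
}
\end{algorithm}

\paragraph{Running time.}
For each basis vector $u$ of $W_{j-1}\otimes\rr^{d_j}$, the vector $u^\top X_{(j)}$ is a contraction of two trains. So we can compute the Gram matrix of these vectors, and each greedy step is an eigenvector computation for a compression of that matrix. Thus \textsf{cover} runs in time polynomial in the length of its input and the size of its output.

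The first lemma bounds this size. It also shows that what is left uncovered is nearly orthogonal to every low-rank tensor, and in particular to every column of our system.

\begin{lemma}\label{lem:cover}
The chain $\textsf{cover}(X,t,\tau)$ has size at most $1+\norm X^2/\tau^2$. If $\norm Y\le1$ and $Y_{(1)},\dots,Y_{(t)}$ have rank at most $r$, then $|\iprod{Q_tX,Y}|\le t\tau\sqrt r$.
\end{lemma}
\begin{proof}
In round $j$, each greedy step raises the potential $\norm{P_jX}^2$ by more than $\tau^2$, and the potential is at most $\norm X^2$. This bounds the size. When the round ends, the matrix $D_jX_{(j)}$ has operator norm at most $\tau$. The singular values of $Y_{(j)}$ sum to at most $\sqrt r$, so $|\iprod{D_jX,Y}|\le\tau\sqrt r$. Now sum over $j$ using~\eqref{eq:nested}.
\end{proof}

The next lemma is the step that fails for signed weights. Below, $Q_t\otimes Q_t$ acts on the first $2t$ factors.

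\begin{lemma}\label{lem:monotone}
If all $w_i\ge0$ and $n\ge2t$, then $\norm{(Q_t\otimes Q_t)M_n}\le\norm{(Q_t\otimes Q_t)M_{2t}}$.
\end{lemma}
\begin{proof}
We have
\[ \norm{(Q_t\otimes Q_t)M_n}^2=\sum_{i,j}w_iw_j\,\iprod{Q_tv_i\tp t,Q_tv_j\tp t}^2\,\iprod{v_i,v_j}^{n-2t}. \]
The last factor is at most $1$, and the others are nonnegative.
\end{proof}

This argument needs two copies of $Q_t$, in order to produce a square. That is why \textsf{extend} passes to the chain $V$, which fails only when $W$ has failed twice. Let $Q^V_t$ be the operator $Q_t$ of the chain $V$.

\begin{lemma}\label{lem:twice}
If $n\ge2t$ and $\psi\in\cH_n$, then $\norm{Q^V_t\psi}\le\norm{(Q_t\otimes Q_t)\psi}$.
\end{lemma}
\begin{proof}
A parsing of length $t$ with at least two failed pieces has no room for a full piece, so its first two pieces are failed. Grouping these parsings by their first piece gives
\[ Q^V_t=\sum_{j=1}^{t-1}D_j\otimes Q_{t-j}. \]
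Since $\psi$ is symmetric, $\iprod{\psi,(D_j\otimes Q_{t-j})\psi}$ does not change if we let $Q_{t-j}$ act on the factors $t+1,\dots,2t-j$ instead. By~\eqref{eq:nested}, the value can only grow if we then replace $Q_{t-j}$ by $Q_t$ on the factors $t+1,\dots,2t$. Summing over $j$ and using $\sum_{j<t}D_j\preceq Q_t$ gives $\iprod{\psi,Q^V_t\psi}\le\iprod{\psi,(Q_t\otimes Q_t)\psi}$.
\end{proof}

We now show that restarts lengthen a chain by a factor $L$ at a cost that does not depend on $L$. Simply using $L$ copies of the chain would cost a factor $L$, which is too much for our application.

\begin{lemma}\label{lem:restart}
Let $W$ be any chain of length $t$. If $t\le n\le Lt$ and $\psi\in\cH_n$, then
\[ \dist(\psi,W^{[L]}_n)^2\le2\norm{Q_t\psi}^2. \]
\end{lemma}
\begin{proof}
To a set of parsings of length $n$ we associate the projection onto the sum of their spaces. Let $\Pi_i$ be the projection for the parsings whose $i$th piece exists and is failed. A parsing has at most $L$ full pieces. So if it has at least $L$ failed pieces, then at least $L$ of them are among its first $2L$ pieces. By the orthogonality in Lemma~\ref{lem:parse},
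\[ \dist(\psi,W_n^{[L]})^2\le\frac1L\sum_{i=1}^{2L}\norm{\Pi_i\psi}^2 . \]
It remains to prove that $\norm{\Pi_i\psi}\le\norm{Q_t\psi}$ for each $i$.

Fix $i$. For $0\le j<n$, let $A_j$ be the projection for the parsings whose first $i-1$ pieces are closed and have total length $j$. These sets of parsings are disjoint, so the $A_j$ have orthogonal ranges. The rest of such a parsing is an arbitrary parsing of length $n-j$, so $A_j$ acts only on the first $j$ factors. Put $\ell_j=\min(t,n-j)$. The $i$th piece is failed exactly when it is one of $E_1,\dots,E_{\ell_j}$. Therefore $\Pi_i=\sum_jA_j\otimes Q_{\ell_j}$, where $Q_{\ell_j}$ acts on the factors $j+1,\dots,j+\ell_j$.

Let $R_\ell$ denote $Q_\ell$ applied to the factors $n,n-1,\dots,n-\ell+1$, in this order. Reversing the factors $j+1,\dots,n$ fixes $\psi$ and commutes with $A_j$. Hence
\[ \norm{\Pi_i\psi}^2=\sum_j\norm{A_jR_{\ell_j}\psi}^2 . \]
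By~\eqref{eq:nested} we have $R_{\ell_j}=R_{\ell_j}R_t$. Also, $R_{\ell_j}$ and $A_j$ act on disjoint factors, and so commute. This gives $\norm{A_jR_{\ell_j}\psi}=\norm{R_{\ell_j}A_jR_t\psi}\le\norm{A_jR_t\psi}$. Summing the squares, we get $\norm{\Pi_i\psi}^2\le\norm{R_t\psi}^2=\norm{Q_t\psi}^2$, where the last step uses symmetry again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extend}]
By Lemma~\ref{lem:cover}, $W$ has size $m\le1+16t^2\norm X^2/\delta^2$. By Lemma~\ref{lem:parse}, $V$ has size $m'\le(3tmd)^3$, and $Z$ has size at most $(3tm'd)^{2L}$. This gives the bounds on size and time.

Every flattening of a column $v_i\tp{2t}$ has rank one. So Lemma~\ref{lem:cover} gives $|\iprod{Q_tX,v_i\tp{2t}}|\le\delta/4$ for all $i$. Averaging over the unknown solution $w$, we get $|\iprod{Q_tX,M_{2t}}|\le\delta/4$. Since $P_tX$ lies in the range of $P_t$,
\begin{align*}
\norm{Q_tM_{2t}}^2\le\norm{P_tX-M_{2t}}^2&=\norm{X-M_{2t}}^2-\norm{Q_tX}^2+2\iprod{Q_tX,M_{2t}}\\
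&\le\norm{X-M_{2t}}^2+\delta/2 .
\end{align*}
Now apply Lemma~\ref{lem:restart} to the chain $V$, followed by Lemmas~\ref{lem:twice} and~\ref{lem:monotone}:
\[ \dist(M_n,Z_n)^2\le2\norm{Q^V_tM_n}^2\le2\norm{(Q_t\otimes Q_t)M_n}^2\le2\norm{(Q_t\otimes Q_t)M_{2t}}^2\le2\norm{Q_tM_{2t}}^2 . \]
The two displays together prove the theorem.
\end{proof}

\section{Learning positive networks}\label{sec:relu}
\subsection{Notation}
Let $h_0,h_1,\dots$ be the orthonormal Hermite polynomials, and write $\sigma=\sum_nc_nh_n$. By Lemma~\ref{lem:coeff}, we have $c_0=1/\sqrt{2\pi}$, $c_1=1/2$, $c_n=0$ for odd $n\ge3$, and $c_n^2=\Theta(n^{-5/2})$ for even $n\ge2$. Also $\sum_nc_n^2=1/2$.

For $\alpha\in\mathbb Z_{\ge0}^d$ with $|\alpha|=n$, let $s_\alpha$ be the normalized sum of the standard basis tensors in which each index $i$ occurs $\alpha_i$ times. These form an orthonormal basis of $\cH_n$, and
\begin{equation}\label{eq:basis}
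\iprod{s_\alpha,v\tp n}=\sqrt{n!}\prod_i\frac{v_i^{\alpha_i}}{\sqrt{\alpha_i!}},\qquad
\Sym(s_\alpha\otimes e_i)=\sqrt{\frac{\alpha_i+1}{n+1}}\;s_{\alpha+e_i}.
\end{equation}
(In this display $v_i$ is a coordinate of $v$.) For $p\in\cH_n$, define the polynomial
\[ Jp(x)=\sum_{|\alpha|=n}\iprod{p,s_\alpha}\prod_ih_{\alpha_i}(x_i). \]
Products of Hermite polynomials are an orthonormal basis of $L^2$, so $J$ is an isometry from $\bigoplus_n\cH_n$ onto $L^2$. For a unit vector $v$ we have $J(v\tp n)=h_n(\iprod{v,x})$ (Lemma~\ref{lem:addition}). Thus a positive network has the expansion
\begin{equation}\label{eq:expansion}
F=\sum_nc_n\,JM_n .
\end{equation}
We write $f(x)=\E[y\mid x]$ and $f=\sum_nJf_n$, with $f_n\in\cH_n$. Then $\iprod{f_n,p}=\E[y\,Jp(x)]$ for $p\in\cH_n$.

\subsection{Algorithm}
By~\eqref{eq:expansion}, if $f$ is close to $F$, then $f_n/c_n$ is a corrupted copy of $M_n$. We estimate it inside a small subspace, and hand the estimate to \textsf{extend} to get subspaces for degrees about $K$ times larger. Each degree serves $K$ higher degrees, and each of these has about $K^{-5/2}$ times its weight in the loss. So only an $O(K^{-3/2})$ fraction of an error is passed on, and we can take $K=\Theta(\gamma^{-2/3})$.

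There is one difficulty. To estimate $\iprod{f_n,z}$ for a basis vector $z$ of a chain, we would like to evaluate $J\Sym(z)$ on the examples, and we do not know how to do this efficiently. (The unbiased estimator of~\cite{DK24} has a variance bound of $2^{O(n)}$.) We replace $z$ by a tensor that is easy to evaluate and that looks almost the same to every column.

\begin{defn}
Let $z_1,\dots,z_q$ be the stored basis of $Z_n$. Tensors $p_1,\dots,p_q\in\cH_n$ are \emph{$\delta$-proxies} for $Z_n$ if
\begin{enumerate}
\item[(a)] $\norm{\sum_a\theta_ap_a}\le\norm\theta$ for all $\theta\in\rr^q$, and
\item[(b)] $\sum_a\iprod{p_a-z_a,v\tp n}^2\le\delta^2$ for all unit vectors $v$.
\end{enumerate}
\end{defn}

Lemma~\ref{lem:proxy} constructs proxies. We now fix the parameters. Put $\delta=(\eps/600)^2$. By the estimates on $c_n$, we can choose $T=O(\delta^{-2/3})$ and an integer $K\ge2$ with $K=O(\gamma^{-2/3})$ such that
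\begin{equation}\label{eq:params}
\sum_{n>T}c_n^2\le\delta,\qquad\text{and}\qquad\sum_{2Kt\le n<2K(t+1)}c_n^2\le\frac\gamma4\,c_{2t}^2\quad\text{for all }t\ge1 .
\end{equation}
Let $\cN=\{n\le T:c_n\ne0\}$. The algorithm divides the labels by $3$. Until the statement of Theorem~\ref{thm:learn}, $y$ and $f$ refer to the rescaled labels, so $\E y^4\le1$ and $\norm f\le1/3$.

\begin{algorithm}[!ht]
~~procedure \textsf{Learn}($\gamma,\eps$)\\
\Begin{
\nl Divide all labels by $3$.

\For{$n\in\cN$, in increasing order}{
\nl Set $t=\lfloor n/(2K)\rfloor$. If $t=0$, let $Z$ be the chain with $Z_j=(\rr^d)\tp j$ for $j\le n$. Otherwise let $Z=\textsf{extend}(X_{2t},t,n,4K,\delta)$.

\nl Let $U_n=Z_n$, with basis $(z_{n,a})_a$. Compute $\delta$-proxies $(p_{n,a})_a$ for it.

\nl From fresh examples, estimate the vector $\big(\E[y\,Jp_{n,a}(x)]\big)_a$ to Euclidean error $\delta|c_n|$. Call the estimate $\theta_n$.

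\nl Set $X_n=c_n^{-1}\sum_a\theta_{n,a}\,z_{n,a}$.
}
\nl Let $g=\sum_{n,a}\theta_{n,a}\,Jp_{n,a}$, and output $\hat f=3g$.
}
\end{algorithm}

If $t\ge1$, then $2t<n<4Kt$. So $X_{2t}$ has already been computed, and the call to \textsf{extend} is valid.

\subsection{Proof of correctness}
We begin with the proxies. They are built by the same greedy procedure, which now sweeps over the $d$ variables instead of the $n$ tensor factors.

\begin{lemma}\label{lem:proxy}
Given a chain $Z$ of length $n$ and size $m$, we can compute $\delta$-proxies for $Z_n$ in time $\mathrm{poly}(d,n,m,1/\delta)$. Each $Jp_a$ can be evaluated at a given point within the same time bound.
\end{lemma}
\begin{proof}
For $Z_0=\rr$ we use the proxy $1$, so assume $n\ge1$. For $j\le n$ and $p\in\cH_j$, define the array $[p]\in(\rr^{n+1})\tp d$, indexed by $\alpha\in\{0,\dots,n\}^d$, by $[p](\alpha)=\iprod{p,s_\alpha}$ if $|\alpha|=j$, and $[p](\alpha)=0$ otherwise. The map $p\mapsto[p]$ is an isometry. We use four facts about it.
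\begin{enumerate}
\item[(i)] $Jp(x)$ is the inner product of $[p]$ with $\bigotimes_i(h_0(x_i),\dots,h_n(x_i))$. So it is efficiently computable when $[p]$ is given as a train.
\item[(ii)] By~\eqref{eq:basis}, $[\Sym(p\otimes e_i)]$ is obtained from $[p]$ by a linear map on the $i$th factor.
\item[(iii)] By~\eqref{eq:basis}, each flattening of $[v\tp j]$ has rank at most $n+1$. Indeed, it has one block of rank at most one for each value of the partial degree $\alpha_1+\dots+\alpha_i$.
\item[(iv)] Setting the entries with $|\alpha|\ne j$ to zero multiplies the rank of a train by at most $n+1$, since the train can keep track of the partial degree.
\end{enumerate}

Put $\tau=\delta/(nd\sqrt{n+1})$ and $R=(n+1)(1+m/\tau^2)$. By induction on $j$, we construct $(j\delta/n)$-proxies for $Z_j$ whose arrays are trains of rank at most $R$.

Suppose we have proxies $p_a$ for the basis $z_a$ of $Z_{j-1}$. The basis of $Z_j$ is $z'_b=\sum_{a,i}O_{b,(a,i)}\,z_a\otimes e_i$, where the matrix $O$ has orthonormal rows. Define
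\[ q_b=\sum_{a,i}O_{b,(a,i)}\Sym(p_a\otimes e_i). \]
These tensors satisfy (a), because
\[ \Big\lVert\sum_b\theta_bq_b\Big\rVert^2\le\sum_i\Big\lVert\sum_a(O^\top\theta)_{(a,i)}\,p_a\Big\rVert^2\le\norm{O^\top\theta}^2=\norm\theta^2 . \]
Fix a unit vector $v$, and let $\Delta=(\iprod{p_a-z_a,v\tp{(j-1)}})_a$. Then $(\iprod{q_b-z'_b,v\tp j})_b=O(\Delta\otimes v)$, which has norm at most $\norm\Delta\le(j-1)\delta/n$.

It remains to bring the ranks back down. Form $X=\sum_b[q_b]\otimes e_b$, which has $d+1$ factors. By (ii), it is a train of rank at most $m^2dR$, and by (a), $\norm X^2\le m$. Run $\textsf{cover}(X,d,\tau)$, and let $P_d$ be the last projection of the resulting chain. Define $p'_b\in\cH_j$ by taking the array $P_d[q_b]$ and setting its entries with $|\alpha|\ne j$ to zero. By Lemma~\ref{lem:cover} and (iv), $[p'_b]$ has rank at most $R$.

We applied the same two projections to every $[q_b]$, so (a) still holds. The second projection does not change inner products with $[v\tp j]$. So for each unit vector $\theta$, Lemma~\ref{lem:cover} and (iii) give
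\[ \Big|\sum_b\theta_b\iprod{q_b-p'_b,v\tp j}\Big|=\big|\iprod{Q_dX,[v\tp j]\otimes\theta}\big|\le d\tau\sqrt{n+1}=\delta/n . \]
Hence the $p'_b$ satisfy (b) with error $j\delta/n$. This completes the induction, and (i) gives the claim about evaluation.
\end{proof}

Let $S_n$ be the linear map $\psi\mapsto(\iprod{p_{n,a},\psi})_a$ on $\cH_n$. By (a), its operator norm is at most one. We call a run of \textsf{Learn} \emph{good} if $\norm{\theta_n-S_nf_n}\le\delta|c_n|$ for all $n\in\cN$.

\begin{lemma}\label{lem:cost}
\textsf{Learn} can be implemented with $(d/\eps)^{O(K)}$ examples and operations, so that its run is good with probability at least $0.99$.
\end{lemma}
\begin{proof}
As long as the estimates are accurate, $\norm{X_n}=\norm{\theta_n}/|c_n|\le1/|c_n|+1=\mathrm{poly}(1/\eps)$. By Theorem~\ref{thm:extend}, every chain then has size at most some $m=(d/\eps)^{O(K)}$. This includes the chains with $t=0$, whose size is at most $d^{2K}$. Each $X_n$ is a train of rank at most $m$, so all chains and proxies are computed in time $(d/\eps)^{O(K)}$. We stop the algorithm if it exceeds this budget.

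It suffices to estimate each of the at most $(T+1)m$ correlations to error $\xi=\delta\min_{n\in\cN}|c_n|/\sqrt m$. Let $p$ be one of the proxies, so that $\norm{Jp}\le1$. Let $\bar y=y$ if $|y|\le2/\xi$, and $\bar y=0$ otherwise. Then $\E(y-\bar y)^2\le(\xi/2)^2\,\E y^4\le\xi^2/4$. By Cauchy--Schwarz, the estimator $\bar y\,Jp(x)$ has bias at most $\xi/2$. Its variance is at most $4/\xi^2$. By Chebyshev's inequality, the average of $O(Tm/\xi^4)$ fresh examples has error at most $\xi$, except with probability $0.01/((T+1)m)$. A union bound finishes the proof.
\end{proof}

Now fix a positive network $F$ with $\sum_iw_i\le1$, and let $M_n$ be its moments. Put $\nu_n=f_n-c_nM_n$ and $\eta=\norm{f-F}$, so that $\sum_n\norm{\nu_n}^2=\eta^2$. We keep track of two quantities:
\[ a^2=\sum_{n\in\cN}c_n^2\dist(M_n,U_n)^2,\qquad b^2=\sum_{n\in\cN}\norm{S_n\nu_n}^2 . \]
The first is the part of $F$ that our subspaces miss. The second is the part of the noise that the algorithm sees. The next lemma says that only this part of the noise can mislead it.

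\begin{lemma}\label{lem:missed}
In a good run, $a\le\sqrt\gamma\,b+4\sqrt\delta$.
\end{lemma}
\begin{proof}
Let $\zeta_n$ be the vector of inner products of $M_n$ with the basis of $U_n$. Averaging (b) over the neurons of $F$ gives
\begin{equation}\label{eq:zeta}
\norm{S_nM_n-\zeta_n}\le\delta .
\end{equation}
Thus $\norm{\theta_n-c_n\zeta_n}\le\norm{S_n\nu_n}+2\delta|c_n|$. Since $X_n\in U_n$,
\[ c_n^2\norm{X_n-M_n}^2=c_n^2\dist(M_n,U_n)^2+\norm{\theta_n-c_n\zeta_n}^2 . \]
Summing over $n$, and using the triangle inequality in $\ell_2$ and $\sum_nc_n^2\le1$, we get
\[ \sum_{n\in\cN}c_n^2\norm{X_n-M_n}^2\le a^2+(b+2\delta)^2 . \]
Degrees $n<2K$ contribute nothing to $a$. For the others we apply Theorem~\ref{thm:extend}, group the terms by $t=\lfloor n/(2K)\rfloor$, and use~\eqref{eq:params}:
\[ a^2\le\frac\gamma2\sum_{t\ge1:\,2t\in\cN}c_{2t}^2\norm{X_{2t}-M_{2t}}^2+\delta\le\frac\gamma2\big(a^2+(b+2\delta)^2\big)+\delta . \]
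As $\gamma\le1$, this gives $a^2\le\gamma(b+2\delta)^2+2\delta$, and the lemma follows.
\end{proof}

The noise that the algorithm sees is also fitted by the hypothesis. This pays for most of the harm that it does.

\begin{lemma}\label{lem:error}
In a good run, $\norm{f-g}\le\sqrt{\eta^2-b^2}+a+3\sqrt\delta$.
\end{lemma}
\begin{proof}
For $n\notin\cN$, set $S_n=0$ and $\theta_n=0$. Then $g=\sum_nJ(S_n^\top\theta_n)$. Let $B_n=I-S_n^\top S_n$, so that
\begin{equation}\label{eq:three}
f_n-S_n^\top\theta_n=B_n\nu_n+c_nB_nM_n+S_n^\top(S_nf_n-\theta_n).
\end{equation}
Since $0\preceq B_n\preceq I$, every $\psi\in\cH_n$ satisfies $\norm{B_n\psi}^2\le\iprod{\psi,B_n\psi}=\norm\psi^2-\norm{S_n\psi}^2$. We bound the three terms of~\eqref{eq:three} in turn.

For the first, $\sum_n\norm{B_n\nu_n}^2\le\eta^2-b^2$.

For the second, let $n\in\cN$. Both vectors in~\eqref{eq:zeta} have norm at most one, so
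\[ \norm{B_nM_n}^2\le\norm{M_n}^2-\norm{\zeta_n}^2+2\delta=\dist(M_n,U_n)^2+2\delta . \]
The degrees outside $\cN$ have $\sum c_n^2\le\delta$ by~\eqref{eq:params}. Hence $\sum_nc_n^2\norm{B_nM_n}^2\le a^2+3\delta$.

For the third, the squared norms sum to at most $\delta^2$, because the run is good. The triangle inequality in $\bigoplus_n\cH_n$ now gives the lemma.
\end{proof}

We can now prove the main theorem. In its statement, $y$ and $f$ refer to the original labels.

\begin{theorem}\label{thm:learn}
Let $\gamma\in(0,1]$ and $\eps\in(0,1/2)$. Let $(x,y)$ have any distribution with $x\sim N(0,I_d)$ and $\E y^4\le1$, and let $f(x)=\E[y\mid x]$. Then \textsf{Learn} uses $(d/\eps)^{O(\gamma^{-2/3})}$ examples and operations, and returns a polynomial $\hat f$ that can be evaluated within the same time bound. With probability at least $0.99$,
\[ \norm{\hat f-f}^2\le(1+\gamma)\inf_F\norm{F-f}^2+\eps, \]
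where $F$ ranges over positive networks of all widths and all total weights. In particular,
\[ \E(\hat f(x)-y)^2\le(1+\gamma)\opt+\eps . \]
\end{theorem}
\begin{proof}
The cost is given by Lemmas~\ref{lem:proxy} and~\ref{lem:cost}. Consider a good run, and note that this event does not refer to any network. We work with the rescaled labels, for which we need additive error $\eps/9$.

Let $F$ be any positive network. Replace it by its nonnegative multiple closest to $f$, which does not increase $\eta=\norm{f-F}$. Then $\norm F\le\norm f\le1/3$ and $\eta\le1/3$. Since the weights are nonnegative, their total is controlled by the mean of $F$:
\[ \sum_iw_i=\sqrt{2\pi}\;\E F(x)\le\sqrt{2\pi}/3<1 . \]
So Lemmas~\ref{lem:missed} and~\ref{lem:error} apply. Together with Cauchy--Schwarz, they give
\[ \norm{f-g}\le\sqrt{\eta^2-b^2}+\sqrt\gamma\,b+7\sqrt\delta\le\sqrt{1+\gamma}\;\eta+7\sqrt\delta . \]
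Squaring, $\norm{f-g}^2\le(1+\gamma)\eta^2+56\sqrt\delta\le(1+\gamma)\eta^2+\eps/9$. Taking the infimum over $F$ and undoing the scaling proves the first inequality. The second follows because the loss of any function $\phi$ is $\norm{\phi-f}^2+\E(y-f(x))^2$.
\end{proof}

With $\gamma=1$, we get loss $2\,\opt+\eps$ in time $\mathrm{poly}(d,1/\eps)$. If $f$ is itself a positive network, the same choice gives $\norm{\hat f-f}^2\le\eps$.

\section{Lower bounds}\label{sec:lower}
We first show that the hypothesis cannot be a positive network. Let $\opt_k$ be the least loss of a positive network of width $k$ and total weight at most one. Algorithms in the next theorem are randomized Turing machines, which read their examples to polynomially many bits.

\begin{theorem}\label{thm:proper}
Fix $\beta\in(0,1)$. Suppose an algorithm runs in time $\mathrm{poly}(d,k,1/\eps)$ and, whenever $x\sim N(0,I_d)$ and $\E y^4\le1$, returns with probability at least $2/3$ a positive network (of any width) with loss at most $k^{1-\beta}\opt_k+\eps$. Then $\mathrm{NP}=\mathrm{RP}$.
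\end{theorem}

We build a network whose neurons encode satisfying assignments of a formula, and whose low moments can be estimated without knowing any such assignment. The encoding is the ``MPC in the head'' idea of Ishai, Kushilevitz, Ostrovsky and Sahai~\cite{IKOS}. It rests on the following theorem of Ben-Or, Goldwasser and Wigderson~\cite{BGW} (see~\cite{AL} for a full proof).

\paragraph{Private computation.}
Fix $s$. Given a Boolean circuit $C$ whose input is divided among $2s+1$ parties, one can construct in polynomial time a protocol, with each party a Boolean circuit using random bits, such that:
\begin{itemize}
\item for all inputs and all random bits, the protocol outputs the value of $C$;
\item the joint view of any $s$ parties (their inputs, random bits and received messages) can be sampled exactly, in polynomial time, given only their inputs and the output.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:proper}]
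Let $\varphi$ be a satisfiable Boolean formula. We show how to find a satisfying assignment with probability $2/3-o(1)$ in polynomial time. Since assignments can be checked, this puts SAT in RP. Let $s$ be an even constant, to be chosen below.

\emph{The encoding.} Apply the theorem above to the circuit $\varphi(a_1\oplus\dots\oplus a_{2s+1})$. Introduce a $\pm1$ variable for each wire of the protocol, and call these variables $\omega_1,\dots,\omega_{m-1}$. Write clauses saying that every gate is correct and that the output is true. Each clause forbids one pattern $(\omega_{i_1},\omega_{i_2},\omega_{i_3})=(b_1,b_2,b_3)$. By the first property, any solution $\omega$ of the clauses yields a satisfying assignment of $\varphi$.

Let $\mathcal D$ be the distribution of $\omega$ when the protocol is run on uniformly random XOR shares of a fixed satisfying assignment. Any $s$ wires are determined by the views of $s$ parties, and the inputs of these parties are independent and uniform. So by the second property, we can sample any $s$ coordinates of $\mathcal D$ without knowing the assignment.

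\emph{The network.} Let $d=m^2$. Let $v\in\rr^d$ consist of $m$ independent blocks, each of the form $\pm(1,\omega)/\sqrt d$ with $\omega\sim\mathcal D$ and an independent uniform sign. Define
\[ F(x)=\tfrac12\E_v\,\sigma(\iprod{v,x}),\qquad k=\lceil d^{12/\beta}\rceil,\qquad\eps=d^{-12}, \]
and let $y$ be $F(x)$ plus independent $N(0,1/k)$ noise. For large $d$ we have $\E y^4\le1$. Averaging over $k$ independent draws of $v$ approximates $F$ with expected squared error at most $1/k$, so $\opt_k\le2/k$. On this distribution, then, the learner returns with probability $2/3$ a positive network $\hat F=\sum_j\hat w_j\sigma(\iprod{u^{(j)},x})$ with
\begin{equation}\label{eq:close}
\norm{\hat F-F}^2\le2k^{-\beta}+\eps\le3d^{-12}.
\end{equation}
It uses at most $d^{C}$ examples and steps, for a constant $C$ that does not depend on $s$.

\emph{Simulating the examples.} If $v'$ is an independent copy of $v$, then $\iprod{v,v'}$ is a sum of $m$ independent symmetric variables bounded by $1/m$. So for $n\ge s$, the moments of $F$ satisfy
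\[ \norm{M_n}^2\le\E\iprod{v,v'}^s\le(s/m)^{s/2}=O(d^{-s/4}). \]
For $n<s$, each entry of $M_n$ involves fewer than $s$ coordinates of $v$. By sampling, we can estimate all these entries to error $d^{-s}$ in time $d^{O(s)}$, with probability $1-o(1)$. By~\eqref{eq:expansion}, this gives an explicit polynomial $\tilde F$ with $\norm{\tilde F-F}^2=O(d^{-s/4})$.

We run the learner on examples generated with $\tilde F$ in place of $F$. The Kullback--Leibler divergence between the two distributions of $d^C$ examples is $d^Ck\norm{\tilde F-F}^2/2$. This is $o(1)$ when $s$ is a large enough constant. By Pinsker's inequality, \eqref{eq:close} still holds with probability $2/3-o(1)$.

\emph{Decoding.} Index the coordinates of $u\in\rr^d$ from $0$, so that the first block is $u_0,\dots,u_{m-1}$. Consider the nonnegative form of degree six
\[ G(u)=\norm u^2\sum_{i=0}^{d-1}\big(du_i^2-\norm u^2\big)^2+d^3\sum_{\text{clauses}}\ \prod_{r=1}^3(u_0+b_ru_{i_r})^2 . \]
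It vanishes at every possible value of $v$. There are at most $8m^3$ distinct clauses, so the absolute values of the coefficients of $G$ sum to $O(d^5)$. Hence $G(u)=\iprod{\Gamma,u\tp6}$ for some $\Gamma\in\cH_6$ of norm $O(d^5)$. Comparing the parts of degree $0$ and $6$ in~\eqref{eq:close}, we get
\[ \sum_j\hat w_j\ge\tfrac12-o(1),\qquad\sum_j\hat w_j\,G(u^{(j)})\le\norm\Gamma\cdot\norm{\hat F-F}/|c_6|=O(1/d). \]
Since all $\hat w_j\ge0$, one of the unit vectors $u=u^{(j)}$ has $G(u)<1/4$. The first sum in $G$ then forces $u_i^2>1/(2d)$ for all $i$. Set $\omega_i=\operatorname{sign}(u_0u_i)$. If $\omega$ violated a clause, that clause would contribute more than $d^3(2/d)^3=8$ to $G(u)$. So $\omega$ satisfies all the clauses. Trying every neuron of $\hat F$, we find a satisfying assignment of $\varphi$.
\end{proof}

Finally we consider the exponent. A CSQ algorithm sees the labels only by submitting functions $\phi$ with $\norm\phi\le1$, and receiving $\E[y\,\phi(x)]$ up to an additive tolerance. \textsf{Learn} is such an algorithm, and both its number of queries and its inverse tolerance are $(d/\eps)^{O(\gamma^{-2/3})}$. The matching bound follows from the known argument of~\cite{DKPZ}, which we repeat to obtain the dependence on $\gamma$.

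\begin{theorem}\label{thm:csq}
For every sufficiently small $\gamma>0$ there is an $\eps>0$ such that the following holds for large $d$. A CSQ algorithm that achieves loss $(1+\gamma)\opt_1+\eps$ with probability $2/3$ must use tolerance $d^{-\Omega(\gamma^{-2/3})}$ or make $2^{\Omega(\sqrt d)}$ queries.
\end{theorem}
\begin{proof}
Let $D$ be the largest integer for which $\rho=\sum_{n\ge D}c_n^2$ is at least $2\gamma$. Then $D=\Theta(\gamma^{-2/3})$ and $\rho=\Theta(\gamma)$. For a unit vector $u$, let $g_u=\rho^{-1/2}\sum_{n\ge D}c_nh_n(\iprod{u,x})$, which has norm one. We take $y=g_u(x)$ and $\eps=\gamma$. Scaling the labels down to get $\E y^4\le1$ changes $\eps$ and the tolerance by factors that depend only on $\gamma$.

The neuron $2\sqrt\rho\,\sigma(\iprod{u,x})$ has loss $1-2\rho$. So a successful hypothesis $\hat f$ has loss at most $1-2\rho+2\gamma\le1-\rho$, and therefore $|\iprod{\hat f/\norm{\hat f},g_u}|\ge\sqrt\rho$.

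By a random choice, there is a set of $2^{\Omega(\sqrt d)}$ unit vectors whose pairwise inner products are at most $d^{-1/4}$ in absolute value. For distinct $u,u'$ in this set, $|\iprod{g_u,g_{u'}}|\le d^{-D/4}$. Put $\xi=\sqrt2\,d^{-D/8}$, which is below $\sqrt\rho$ for large $d$. If $\norm\phi\le1$ and $|\iprod{\phi,g_u}|\ge\xi$ for $r$ vectors $u$ in the set, then with suitable signs,
\[ r^2\xi^2\le\Big\lVert\sum\pm g_u\Big\rVert^2\le r+r^2d^{-D/4}, \]
and so $r\le d^{D/4}$. Now draw $u$ uniformly from the set, and answer $0$ whenever this is valid. An algorithm making $q$ queries of tolerance at least $\xi$ succeeds with probability at most $(q+1)\,d^{D/4}\,2^{-\Omega(\sqrt d)}$.
\end{proof}

\appendix
\section{Auxiliary lemmas}
We record two standard facts about the Hermite polynomials $\mathrm{He}_n=\sqrt{n!}\,h_n$.

\begin{lemma}\label{lem:coeff}
The Hermite coefficients of $\sigma$ satisfy $c_0=1/\sqrt{2\pi}$, $c_1=1/2$, $\sum_nc_n^2=1/2$, and $c_n=0$ for odd $n\ge3$. For $n=2r+2$,
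\[ c_n^2=\frac{\binom{2r}{r}4^{-r}}{2\pi\,n(n-1)}=\Theta(n^{-5/2}). \]
\end{lemma}
\begin{proof}
For a standard Gaussian $z$, the first three values are $\E\sigma(z)$, $\E z\sigma(z)$ and $\E\sigma(z)^2$. For $n\ge2$, integrating by parts twice gives $\E[\sigma(z)\mathrm{He}_n(z)]=\mathrm{He}_{n-2}(0)/\sqrt{2\pi}$. This vanishes for odd $n$. For even $n$ we use $\mathrm{He}_{2r}(0)^2=(2r)!\binom{2r}r4^{-r}$, and Stirling's formula gives the order of magnitude.
\end{proof}

\begin{lemma}\label{lem:addition}
For every unit vector $v$, we have $J(v\tp n)(x)=h_n(\iprod{v,x})$.
\end{lemma}
\begin{proof}
The generating function of the Hermite polynomials is $e^{\lambda z-\lambda^2/2}=\sum_n\lambda^nh_n(z)/\sqrt{n!}$. Since $\norm v=1$,
\[ e^{\lambda\iprod{v,x}-\lambda^2/2}=\prod_ie^{\lambda v_ix_i-\lambda^2v_i^2/2}. \]
Comparing the coefficients of $\lambda^n$ and using~\eqref{eq:basis} gives the claim.
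\end{proof}

\end{document}
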